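\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{The sharp integrability condition for the H\"older continuity of signed distributional solutions to the porous medium and fast diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine exactly how much integrability makes the sign-changing distributional solutions of
$$\frac{\partial}{\partial t}\big(|u|^{q-1}u\big)-\Delta u=0,\qquad q>0,\quad q\neq 1,$$
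regular. All solutions in $L^r_{loc}$ are locally H\"older continuous if and only if
$$r\geqslant r_*:=\max_{y>0}\Big(\frac{y}{1+y}+\frac{q}{1+y^q}\Big)\quad\text{and}\quad 2r\geqslant N(q-1).$$
For $r<r_*$ there are solutions which vanish outside a space-time ball and are unbounded on each of its open subsets. Thus the theorem of Dahlberg and Kenig on non-negative distributional solutions is false for signed ones. The number $r_*$ is also the exact threshold for uniqueness in the Cauchy problem.
\end{abstract}

\section{Introduction and main results}

The subject of this paper is the equation
\begin{equation}\label{eq}
\frac{\partial}{\partial t}\big(|u|^{q-1}u\big)-\Delta u=0,\qquad (x,t)\in\Omega_T:=\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^N$ is open, $N\geqslant1$, $q>0$ and $q\ne1$. We abbreviate
$$[y]^\alpha:=|y|^{\alpha-1}y,\qquad \bar q:=\max(1,q).$$
In terms of $v=[u]^q$ and $m=1/q$, equation \eqref{eq} reads $v_t=\Delta [v]^m$. It is the porous medium equation for $q<1$ and the fast diffusion equation for $q>1$. A \emph{distributional solution} is a function $u\in L^{\bar q}_{loc}(\Omega_T)$ such that
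$$\iint_{\Omega_T}\big([u]^q\varphi_t+u\,\Delta\varphi\big)\,dx\,dt=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega_T).$$
Nothing is assumed about the sign, the boundedness or the derivatives of $u$. The letter $\gamma$ stands for positive constants depending only on $N$, $q$ and the exponent $r$ under consideration. Constants with further dependences are denoted by $C$.

Our results are governed by the number
\begin{equation}\label{rstar}
r_*=r_*(q):=\max_{y>0}\Big(\frac{y}{1+y}+\frac{q}{1+y^q}\Big).
\end{equation}
It does not depend on the dimension, and $\bar q<r_*<q+1$.

\begin{theorem}\label{th1}
Let $r\geqslant\bar q$. Every distributional solution $u\in L^r_{loc}(\Omega_T)$ of \eqref{eq} has a locally H\"older continuous representative if and only if
\begin{equation}\label{range}
r\geqslant r_*\qquad\text{and}\qquad 2r\geqslant N(q-1).
\end{equation}
Under \eqref{range} we also have $Du\in L^2_{loc}(\Omega_T)$, so $u$ is a weak solution in the usual sense.
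\end{theorem}

The second condition in \eqref{range} is void for $q<1$. It is familiar from the theory of local boundedness, where it excludes point singularities. The first condition excludes singularities of a different kind.

\begin{theorem}\label{th2}
Let $\bar q\leqslant r<r_*$. Let $\bar u$ be a continuous distributional solution of \eqref{eq}, for instance $\bar u=0$, and let $\cB\Subset\Omega_T$ be an open ball of $\R^{N+1}$. There are infinitely many distributional solutions $u$ such that
$$u=\bar u\ \text{ outside }\cB,\qquad u-\bar u\in C\big([0,T];L^r(\Omega)\big),$$
and $u$ is essentially unbounded from above and from below on every non-empty open subset of $\cB$.
\end{theorem}

In particular, for $r<r_*$ the Cauchy problem with zero initial datum has non-trivial, compactly supported solutions in $C([0,T];L^r(\R^N))$. Uniqueness is restored exactly at $r_*$. Consider the two conditions
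\begin{equation}\label{condA}
u\in L^{r_*}_{loc}(\Omega_T),
\end{equation}
\begin{equation}\label{condB}
u\ \text{ is locally bounded from below in }\Omega_T.
\end{equation}

\begin{theorem}\label{th3}
Let $u_1,u_2$ be distributional solutions of \eqref{eq}, each satisfying \eqref{condA} or \eqref{condB}. Then
\begin{equation}\label{kato}
\frac{\partial}{\partial t}\big([u_1]^q-[u_2]^q\big)_+\leqslant\Delta(u_1-u_2)_+\qquad\text{in the sense of distributions.}
\end{equation}
Suppose further that $\Omega=\R^N$, that $[u_1]^q-[u_2]^q$ has essential limit zero in $L^1_{loc}(\R^N)$ as $t\downarrow0$, and, if $q<1$, that $u_1-u_2\in L^1(\Omega_T)$. Then $u_1=u_2$ a.e.
\end{theorem}

The regularity and uniqueness statements are both derived from the following approximation property.

\begin{propo}\label{pr1}
Let $u$ be a distributional solution of \eqref{eq} satisfying \eqref{condA} or \eqref{condB}. Every point of $\Omega_T$ lies in an open cylinder $Q\Subset\Omega_T$ in which there are bounded weak solutions $u_j$, with smooth initial and boundary data, such that
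\begin{equation}\label{approx}
u_j\to u\quad\text{and}\quad [u_j]^q\to[u]^q\qquad\text{in }L^1_{loc}(Q).
\end{equation}
The same $Q$ can be used for two given solutions. If $u$ is locally bounded, the $u_j$ can be chosen uniformly bounded.
\end{propo}

Equation \eqref{eq} is the case $p=2$ of the doubly nonlinear equation
$$\frac{\partial}{\partial t}[u]^q-\operatorname{div}\big(|Du|^{p-2}Du\big)=0.$$
For signed solutions which are \emph{locally bounded and have finite energy}, H\"older continuity is now well understood, also with measurable coefficients. See \cite{DF,DiB,Liao} for $p=2$ or $q=1$, and \cite{BDL,BDLS,LS} for the homogeneous, doubly degenerate and doubly singular cases. The supercritical mixed cases were treated in \cite{CHSSY} for non-negative solutions and by Skrypnik \cite{Skr} for signed ones. Cassanello, Henriques, Kurki Sch\"atzler and Liao \cite{CHSL} then settled the critical cases and constructed discontinuous solutions beyond them. In these results signed solutions turn out to be H\"older continuous in the same ranges as non-negative ones. We ask what remains of this when the a priori assumptions are removed.

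For the heat equation no such assumptions are needed, by Weyl's lemma. Dahlberg and Kenig \cite{DK} proved the same for \emph{non-negative} solutions of the porous medium equation; see also \cite{DasK}. For signed solutions, the classical uniqueness arguments require boundedness \cite{BC}, or an integrable time derivative \cite{HP}, or $u,[u]^q\in L^2$ (the duality method), or $u\in L^{q+1}$ (the $H^{-1}$ method); see \cite{Vaz}. To our knowledge it was not known whether any extra assumption is necessary. Theorem \ref{th2} shows that one is, and Theorems \ref{th1} and \ref{th3} give the optimal one among Lebesgue spaces, endpoint included.

For the $p$-Laplacian, very weak solutions are known to be weak solutions when their gradient is integrable to a power sufficiently close to $p$, see \cite{IS,KL}. Colombo and Tione \cite{CT} showed that this fails for smaller powers. These results leave a gap between the counterexamples and the regularity theorems. For \eqref{eq} we close the corresponding gap by means of the following inequalities. Here $Q=B\times(t_1,t_2)$, where $B$ is a ball, and $\partial_pQ$ is the parabolic boundary. The spaces $\cV$ and $\cW$ are defined in Section \ref{notation}; the elements of $\cW$ vanish on $\partial_pQ$.

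\begin{theorem}\label{th4}
{\rm(i)} Let $a,b\in L^\infty(Q)$ be non-negative and satisfy $a_t+\Delta b=0$ in the sense of distributions. Then for every $z\in\cW$
\begin{equation}\label{key}
\iint_Q(a+\Delta z)_+\,(b-z_t)_+\,dx\,dt\geqslant\iint_Q\big(ab+b\,\Delta z-a\,z_t\big)\,dx\,dt.
\end{equation}
{\rm(ii)} Let $z=z_0+z_1$, where $z_0\in\cW$, $z_1\in\cV$ and $z_1\geqslant0$ on $\partial_pQ$. Then
\begin{equation}\label{abp}
\Big(\iint_Q z_-\,dx\,dt\Big)^2\leqslant C(Q)\iint_Q(\Delta z)_+\,(z_t)_-\,dx\,dt.
\end{equation}
\end{theorem}

Let us describe the proofs and the origin of the ideas. Locally, a solution of \eqref{eq} has a potential $w$ with $\Delta w=[u]^q$ and $w_t=u$. So the equation says that the pair $(X,Y)=(\Delta w,w_t)$ lies on the curve $X=[Y]^q$. Rapid oscillations of $w$ can move this pair horizontally or vertically. Alternating the two moves, one can send the error in the equation to infinity through the quadrant $X<0<Y$, which a non-negative solution cannot use. This is the method of staircase laminates of Faraco \cite{Far}; see also \cite{AFS}, and \cite{MRS} for parabolic systems. The particular staircase that we use, and with it the function maximized in \eqref{rstar}, comes from \cite{CT}.

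The main point is that no other construction can do better. Inequality \eqref{key} is a parabolic relative of \v Sver\'ak's quasiconvexity theorem for the determinant restricted to positive definite matrices \cite{Sv}. Inequality \eqref{abp} is an energy version of the Aleksandrov--Krylov--Tso maximum principle \cite{Tso}. As in those results the proof uses a contact set, which here comes from an obstacle problem for the heat operator. We average \eqref{key} along the staircase, in the way that Burkholder's function is obtained from dilates of a single function in \cite{BM}. This gives a stable maximum principle for the potential precisely at the exponent $r_*$.

\begin{remark}
The substitution $y\mapsto y^{-q}$ gives $r_*(1/q)=r_*(q)/q$. Hence for $v_t=\Delta[v]^m$ condition \eqref{condA} reads $v\in L^{r_*(m)}_{loc}$. For example, when $m=2$ the equation makes sense in $L^2$, the $H^{-1}$ method needs $L^3$, and the true threshold is $r_*(2)\approx2.09$.
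\end{remark}

\begin{remark}
If $N=1$, $p\neq2$ and $v_t=([v_x]^{p-1})_x$, then $u=[v_x]^{p-1}$ solves \eqref{eq} with $q=1/(p-1)$. Conversely, $v=w_x$ solves this equation if $w$ is a potential of $u$. So all very weak solutions of the one-dimensional parabolic $p$-Laplace equation with $v_x\in L^s_{loc}$ have a H\"older continuous gradient if and only if $s\geqslant r_*(p-1)$. For $p\ne2$ and $N\geqslant2$ we do not determine the sharp exponent.
\end{remark}

Section 2 contains the tools. The maximum principle is proved in Section 3, Proposition \ref{pr1} in Section 4, and Theorems \ref{th1} and \ref{th3} in Section 5. Theorems \ref{th4} and \ref{th2} are proved in Appendices A and B, which rely only on Section 2.

\section{Preliminaries}

\subsection{Notations}\label{notation}

We write $a_\pm=\max(\pm a,0)$ and
$$\cL z:=(\Delta z,z_t).$$
For $Q=B\times(t_1,t_2)$ we put $\Sigma=\partial B\times(t_1,t_2)$. The inverse of the Laplacian in $B$ with zero boundary values is denoted by $\Delta^{-1}$. We omit $dx\,dt$ from space-time integrals.

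Let $\cV$ be the set of functions $z$ such that $z,Dz,D^2z,z_t\in L^s(Q)$ for every $s<\infty$. These functions are continuous on $\overline Q$. With $\alpha=(q+1)/q$, the exponent conjugate to $q+1$, let
$$\cW:=\big\{z\in L^\alpha\big(t_1,t_2;W^{2,\alpha}(B)\cap W_0^{1,\alpha}(B)\big):\ z_t\in L^{q+1}(Q),\ z(\cdot,t_1)=0\big\},$$
with the norm $\|\Delta z\|_\alpha+\|z_t\|_{q+1}$. Smooth functions vanishing on $\partial_pQ$ are dense in $\cW$. To see this, extend $z$ by zero to $t<t_1$, apply the Dirichlet heat semigroup in $x$, and take a one-sided mollification in $t$. Both operations commute with $\cL$. By density,
\begin{equation}\label{null}
-\int_{t_1}^t\!\int_Bz_t\,\Delta z=\frac12\int_B|Dz(x,t)|^2\,dx\qquad\text{for }z\in\cW,\ t\in[t_1,t_2].
\end{equation}

\subsection{Bounded Weak Solutions}

We use the following classical facts. For existence and (i)--(iii) see \cite{AL,Otto} and \cite[Chapters 3, 5, 6]{Vaz}; for (iv) see \cite{DF,Liao}.

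\begin{lemma}\label{classical}
For $g\in C^\infty(\overline Q)$ there is a weak solution $u$ of \eqref{eq} in $Q$ with $u-g\in L^2(t_1,t_2;W^{1,2}_0(B))$, $[u]^q\in C([t_1,t_2];L^1(B))$, $u(\cdot,t_1)=g(\cdot,t_1)$ and $|u|\leqslant\sup|g|$. These solutions have the following properties.

{\rm(i)} Any two of them satisfy \eqref{kato} in $Q$.

{\rm(ii)} If $u_1,u_2$ have the data $g_1,g_2$, then
\begin{equation}\label{contr}
\sup_t\int_B\big|[u_1]^q-[u_2]^q\big|\operatorname{dist}(x,\partial B)\,dx+\iint_Q|u_1-u_2|\leqslant C(Q)\,d(g_1,g_2),
\end{equation}
where
$$d(g_1,g_2):=\big\|[g_1]^q-[g_2]^q\big\|_{L^1(B\times\{t_1\})}+\|g_1-g_2\|_{L^1(\Sigma)}.$$

{\rm(iii)} Let $\beta$ be piecewise linear, continuous and non-decreasing, and let $H(y)=q\int_0^y|s|^{q-1}\beta(s)\,ds$ and $J(y)=\int_0^y\beta(s)\,ds$. Then $\partial_tH(u)+\beta'(u)|Du|^2=\Delta J(u)$ in the sense of distributions.

{\rm(iv)} On each compact subset of $Q$ the solution is H\"older continuous, with an exponent and a norm that depend on $g$ only through $\sup|g|$.
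\end{lemma}

Estimate \eqref{contr} is the $L^1$ contraction with the weight that solves $-\Delta\vartheta=1$ in $B$, $\vartheta=0$ on $\partial B$.

\subsection{Two Auxiliary Problems}

\begin{lemma}\label{obstacle}
Let $z\in\cV$ with $z\geqslant0$ on $\partial_pQ$, and let $c\in L^\infty(Q)$. There is $h\in\cV$ such that $h=0$ on $\partial_pQ$, $h\leqslant z$, and $h_t-\Delta h\leqslant c$ a.e., with equality a.e. on $\{h<z\}$.
\end{lemma}

\begin{proof}
We use the standard bounded penalization. Put $\mu=(c-z_t+\Delta z)_+$ and $\chi_\epsilon(s)=\min\big(1,(1+s/\epsilon)_+\big)$. Solve
$$\partial_th_\epsilon-\Delta h_\epsilon=c-\mu\,\chi_\epsilon(h_\epsilon-z)\ \text{ in }Q,\qquad h_\epsilon=0\ \text{ on }\partial_pQ.$$
By the $L^s$ estimates for the heat equation, the $h_\epsilon$ are bounded in each of the norms defining $\cV$. The function $h_\epsilon-z$ is subcaloric where it is positive, so $h_\epsilon\leqslant z$. A subsequence converges uniformly, and its limit has the required properties.
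\end{proof}

\begin{lemma}\label{monotone}
Let $\Phi(x,t,X)$ be measurable in $(x,t)$, and continuous and non-decreasing in $X\in\R$. Assume that $|\Phi|\leqslant C(1+|X|^{1/q})$ and $X\Phi\geqslant C^{-1}|X|^\alpha-C$. Then there is $z\in\cW$ with $z_t=\Phi(x,t,\Delta z)$ a.e. in $Q$.
\end{lemma}

\begin{proof}
We use the monotonicity method \cite[Chapter 2]{Lions}. Let $z_n$ be the Galerkin approximations in the span of the first $n$ Dirichlet eigenfunctions, with $z_n(\cdot,t_1)=0$. Testing with $-\Delta z_n$ gives
$$\frac12\int_B|Dz_n(x,t)|^2\,dx+\int_{t_1}^t\!\int_B\Phi(\cdot,\Delta z_n)\,\Delta z_n=0.$$
Hence, along a subsequence, $\Delta z_n\rightharpoonup\Delta z$ in $L^\alpha$, $\Phi(\cdot,\Delta z_n)\rightharpoonup z_t$ in $L^{q+1}$, and $Dz_n(\cdot,t_2)\rightharpoonup Dz(\cdot,t_2)$ in $L^2$, for some $z\in\cW$. By \eqref{null},
$$\limsup_{n\to\infty}\iint_Q\Phi(\cdot,\Delta z_n)\,\Delta z_n\leqslant\iint_Qz_t\,\Delta z,$$
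and Minty's lemma gives $z_t=\Phi(\cdot,\Delta z)$.
\end{proof}

\subsection{Algebraic Lemmas}

The function maximized in \eqref{rstar} tends to $q$ as $y\to0$ and to $1$ as $y\to\infty$. It exceeds $q$ for small $y$ if $q>1$, and it exceeds $1$ for large $y$ if $q<1$. So $\bar q<r_*<q+1$, and the maximum is attained at some $\kappa\in(0,\infty)$, which we fix.

For $r\geqslant\bar q$ and $Z=(X,Y)\in\R^2$ put
$$\rho(Z):=[Y]^r-[X]^{r/q},\qquad \ell(Z):=\max\big((X_-)^{1/q},\,Y_+/\kappa\big),\qquad S:=\{X\leqslant[Y]^q\}=\{\rho\geqslant0\}.$$
The function $\rho$ measures the error in the equation $X=[Y]^q$. It is strictly decreasing in $X$ and strictly increasing in $Y$. Homogeneity will always refer to the dilations $(X,Y)\mapsto(\lambda^qX,\lambda Y)$, so that $\rho$ has degree $r$ and $\ell$ has degree $1$. We also set
$$P:=(-1,\kappa),\qquad P_+:=(\kappa^q,\kappa),\qquad P_-:=(-1,-1).$$
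Note that $\rho(P_\pm)=0$.

\begin{lemma}\label{geom}
The set $S\cap\{\ell=1\}$ is the union of the horizontal segment $[P,P_+]$ and the vertical segment $[P,P_-]$. Each of its points has the form
\begin{equation}\label{sigma}
Z=\sigma P+(1-\sigma)P_\pm,\qquad 0\leqslant\sigma\leqslant\min\big(1,\gamma\rho(Z)\big).
\end{equation}
On $S\setminus\{0\}$ we have
\begin{equation}\label{size}
\gamma^{-1}\big(|X|^{1/q}+|Y|+\rho^{1/r}\big)\leqslant\ell\leqslant\gamma\big(|Y|+\rho^{1/r}\big),\qquad 0\leqslant[Y]^q-X\leqslant\gamma\,\ell^{q-r}\rho\leqslant\gamma\,\rho^{q/r}.
\end{equation}
\end{lemma}

\begin{proof}
The description of the set follows from the definitions. On each segment $\rho$ is a strictly increasing function of $\sigma$, which vanishes at $\sigma=0$ and has a positive derivative there. This gives \eqref{sigma}. On both segments $[Y]^q-X\leqslant\gamma\sigma$, and $|Y|+\rho^{1/r}$ does not vanish. Since $\ell>0$ on $S\setminus\{0\}$, \eqref{size} follows by homogeneity.
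\end{proof}

For $a,b>0$ define
$$G_{a,b}(X,Y):=(a+X)_+(b-Y)_+-(a+X)(b-Y)=\begin{cases}0,& X\geqslant-a\text{ and }Y\leqslant b,\\ (a+X)(Y-b),&\text{otherwise.}\end{cases}$$
The next lemma is the only place in the regularity proof where the exact value of $r_*$ is used.

\begin{lemma}\label{burk}
Let $r=r_*$, and put
$$a_0=\frac{r-q}{r},\qquad b_0=\frac{\kappa(r-1)}{r},\qquad\theta=\frac{r}{(r-1)(r-q)},\qquad c_0=\theta+\int_1^\infty\lambda^{r-q-2}\,d\lambda.$$
Then the function
$$F:=\theta\,G_{a_0,b_0}+\int_1^\infty G_{\lambda^q,\kappa\lambda}\;\lambda^{r-q-2}\,d\lambda$$
vanishes on $U:=\{X\geqslant-a_0,\ Y\leqslant b_0\}$, and
\begin{equation}\label{Fbound}
F(X,Y)\leqslant c_0\,XY+\gamma\,\rho(X,Y)\qquad\text{on }S\setminus U.
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds because $a_0<1$ and $b_0<\kappa$. For the second, introduce
$$E(Z,\lambda):=\frac{Y\lambda^{r-1}}{r-1}-\frac{\kappa X\lambda^{r-q}}{r-q}-\frac{\kappa\lambda^r}{r}-\frac{XY\lambda^{r-q-1}}{q+1-r}.$$
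Its derivative is $\partial_\lambda E=(\lambda^q+X)(Y-\kappa\lambda)\lambda^{r-q-2}$. Let $Z\notin U$, so that $\ell=\ell(Z)>0$. For $\lambda<\ell$ we have $\partial_\lambda E=G_{\lambda^q,\kappa\lambda}(Z)\lambda^{r-q-2}$. For $\lambda\geqslant\ell$ we have $G_{\lambda^q,\kappa\lambda}(Z)=0$ and $\partial_\lambda E\leqslant0$. By the choice of the constants,
$$\theta\,G_{a_0,b_0}(Z)=\theta\,(a_0Y-b_0X-a_0b_0+XY)=E(Z,1)+c_0XY.$$
Consequently
$$F(Z)=c_0XY+E\big(Z,\max(1,\ell)\big)\leqslant c_0XY+E(Z,\ell).$$
The function $E(Z,\ell(Z))$ is homogeneous of degree $r$. So it remains to show that $E(\cdot,1)\leqslant\gamma\rho$ on the two segments of Lemma \ref{geom}. Since $E(\cdot,1)$ is affine on each of them, by \eqref{sigma} it suffices to show that the following two numbers vanish:
\begin{equation}\label{Epm}
\begin{aligned}
E(P_+,1)&=\kappa\Big(\frac1{r(r-1)}-\frac{\kappa^q}{(r-q)(q+1-r)}\Big),\\
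E(P_-,1)&=q\Big(\frac{\kappa}{r(r-q)}-\frac1{(r-1)(q+1-r)}\Big).
\end{aligned}
\end{equation}
Put
$$s_1=\frac{\kappa}{1+\kappa},\qquad s_2=\frac1{1+\kappa},\qquad s_3=\frac q{1+\kappa^q},\qquad s_4=\frac{q\kappa^q}{1+\kappa^q}.$$
Then $r=s_1+s_3$, $r-1=s_3-s_2$, $r-q=s_1-s_4$ and $q+1-r=s_2+s_4$. The fact that $\kappa$ is a critical point in \eqref{rstar} means that $s_1s_2=s_3s_4$. Multiplying out, with $s=s_1-s_2+s_3-s_4=2r-q-1>0$, we find
\begin{gather*}
r(r-q)=s_1s,\qquad(r-1)(q+1-r)=s_2s,\\
r(r-1)=s_3s,\qquad(r-q)(q+1-r)=s_4s.
\end{gather*}
As $s_1/s_2=\kappa$ and $s_4/s_3=\kappa^q$, both numbers in \eqref{Epm} are zero.
\end{proof}

\subsection{A De Giorgi Type Lemma}

The following is a version of the usual supremum estimate. We give the proof because the approximating solutions converge only in $L^{\bar q}_{loc}$, and because we need the case $2r=N(q-1)$.

\begin{lemma}\label{degiorgi}
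Let $u$ be the limit, in the sense of \eqref{approx}, of solutions $u_j$ from Lemma \ref{classical}. Assume that $u\in L^r_{loc}(Q)$, where $r\geqslant\bar q$ and $2r\geqslant N(q-1)$, at least one of these inequalities being strict. Then $u\in L^\infty_{loc}(Q)$.
\end{lemma}

\begin{proof}
Let $Q'\subset Q''\Subset Q$ be cylinders with $\operatorname{dist}(Q',\partial Q'')\geqslant\sigma$, where $\sigma\in(0,1)$. Let $\zeta\in C_c^\infty(Q'')$ be a standard cutoff function equal to $1$ on $Q'$. For $k\geqslant1$ use Lemma \ref{classical}(iii) with
$$\beta(y)=\operatorname{sign}(y)\min\big((|y|-k)_+,\sigma k\big).$$
Then $H\geqslant\gamma^{-1}k^{q-1}\beta^2$, $2J\geqslant\beta^2$ and $H+J\leqslant2k|y|^{\bar q}\mathbf 1_{\{|y|>k\}}$. Testing with $\zeta^2$ gives
$$k^{q-1}\sup_t\int_B|\zeta\beta(u_j)|^2\,dx+\iint_Q\big|D(\zeta\beta(u_j))\big|^2\leqslant\frac{\gamma}{\sigma^2}\iint_{Q''}(H+J)(u_j).$$
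We apply the embedding $\iint|f|^{2+4/N}\leqslant\gamma\big(\iint|Df|^2\big)\big(\sup_t\int f^2\big)^{2/N}$ to $f=\zeta\beta(u_j)$ and let $j\to\infty$. Writing
$$\mu(k):=\big|Q'\cap\{|u|>(1+\sigma)k\}\big|,\qquad I(k):=k^{r-\bar q}\iint_{Q''\cap\{|u|>k\}}|u|^{\bar q},$$
we obtain
\begin{equation}\label{dg}
k^r\mu(k)\leqslant\gamma\,\sigma^{-\gamma}\,k^{-\tau}I(k)^{1+2/N},\qquad\tau:=1-\bar q+\tfrac2N(r+q-\bar q).
\end{equation}
By our assumptions $\tau\geqslant0$, and either $\tau>0$ or $r>\bar q$.

Fix $k_0\geqslant1$ and let $y=\iint_{Q''\cap\{|u|>k_0\}}|u|^r$. Then $I(k)\leqslant y$ for $k\geqslant k_0$. Moreover $\int_{k_0}^\infty k^{-\tau-1}I(k)\,dk\leqslant\gamma y$. This is clear if $\tau>0$, and it follows from Fubini's theorem if $r>\bar q$. Hence \eqref{dg} yields
$$\iint_{Q'\cap\{|u|>(1+\sigma)k_0\}}|u|^r=(1+\sigma)^r\Big(k_0^r\mu(k_0)+r\int_{k_0}^\infty k^{r-1}\mu(k)\,dk\Big)\leqslant\gamma\,\sigma^{-\gamma}y^{1+2/N}.$$
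Iterate this over nested cylinders with $\sigma_n=2^{-n}\sigma_0$ and $k_{n+1}=(1+\sigma_n)k_n$. The corresponding integrals satisfy $y_{n+1}\leqslant C\,2^{\gamma n}y_n^{1+2/N}$, with $C$ independent of $k_0$. Since $y_0\to0$ as $k_0\to\infty$, we get $y_n\to0$ for large $k_0$. The sequence $k_n$ is bounded, and the lemma follows.
\end{proof}

\section{A Maximum Principle for Approximate Potentials}

In this section and the next, $r=r_*$.

\begin{propo}\label{mp}
Let $\psi\in\cV$ satisfy $\Delta\psi=[\psi_t]^q$ and $|\psi_t|\leqslant M$ in $Q$. Let $w_n\in\cV$ be such that each $\cL w_n$ is bounded, $w_n\leqslant\psi$ on $\partial_pQ$, and
$$\delta_n:=\iint_Q\rho(\cL w_n)_+\longrightarrow0.$$
Then $(w_n-\psi)_+\to0$ in $L^1(Q)$.
\end{propo}

We drop the index $n$, assume $\delta\leqslant1$, and write $(X_0,Y_0)=\cL\psi$. In this section $C$ depends only on $N$, $q$, $M$ and $Q$.

\subsection{Reduction to a Super-Solution}

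Let $f=\rho(\cL w)_+\in L^\infty(Q)$. Lemma \ref{monotone} applies to
$$\Phi(x,t,X)=\Big[\,[X+X_0(x,t)]^{r/q}+f(x,t)\Big]^{1/r}-Y_0(x,t).$$
It gives $z\in\cW$ such that the pair $Z=(X,Y):=\cL(\psi+z)$ satisfies
\begin{equation}\label{super}
\rho(Z)=f\geqslant0\qquad\text{a.e. in }Q.
\end{equation}
In particular $Z\in S$ a.e. Since $\rho(Z)\geqslant\rho(\cL w)$, the inequalities $X>\Delta w$ and $Y<w_t$ cannot hold at the same point. So the right-hand side of \eqref{abp} vanishes for the function $z+(\psi-w)$, and we conclude that $w-\psi\leqslant z$. As $z_t=Y-Y_0$ and $z(\cdot,t_1)=0$, it suffices to prove that
\begin{equation}\label{goal}
\iint_Q|Y-Y_0|\to0\qquad\text{as }\delta\to0.
\end{equation}

\subsection{A Truncated Energy Estimate}

Let $a\geqslant M^q$ and $b\geqslant M$ be constants. The functions $a+X_0$ and $b-Y_0$ are admissible coefficients in Theorem \ref{th4}(i), because $\partial_tX_0=\Delta Y_0$. With these coefficients \eqref{key} becomes
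\begin{equation}\label{ab}
\iint_Q(X-X_0)(Y-Y_0)\leqslant\iint_QG_{a,b}(Z).
\end{equation}

Write $\ell=\ell(Z)$, which belongs to $L^{q+1}(Q)$, and let $\ell_0=\min(a_0^{1/q},b_0/\kappa)$. For $K\geqslant K_0:=(M+1)/\ell_0$ consider the set
$$A_K:=\{X\geqslant-a_0K^q,\ Y\leqslant b_0K\}\subset Q,\qquad\text{so that}\quad\{\ell\leqslant\ell_0K\}\subset A_K\subset\{\ell\leqslant K\}.$$
We use \eqref{ab} for $(a,b)=(a_0K^q,b_0K)$ with the weight $\theta$, and for $(a,b)=(K^q\lambda^q,\kappa K\lambda)$, $\lambda>1$, with the weight $\lambda^{r-q-2}d\lambda$. The total weight is $c_0$. For all these pairs $|G_{a,b}(Z)|\leqslant\gamma\ell^{q+1}$, so Fubini's theorem applies. Since $G_{K^qa,Kb}(X,Y)=K^{q+1}G_{a,b}(X/K^q,Y/K)$, Lemma \ref{burk} and \eqref{super} give
$$\iint_Q(X-X_0)(Y-Y_0)\leqslant\frac{K^{q+1}}{c_0}\iint_QF\Big(\frac X{K^q},\frac YK\Big)\leqslant\iint_{Q\setminus A_K}XY+\gamma K^{q+1-r}\delta.$$
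The integral of $XY$ over $Q\setminus A_K$, for which we have no uniform bound, appears on both sides and cancels. What remains is
\begin{equation}\label{cancel}
\iint_{A_K}(X-X_0)(Y-Y_0)\leqslant\iint_{Q\setminus A_K}\big(X_0Y+XY_0-X_0Y_0\big)+\gamma K^{q+1-r}\delta.
\end{equation}
Outside $A_K$ we have $\ell\geqslant1$, so the integrand on the right is at most $C\ell^{\bar q}$. To treat the left-hand side put
$$\mathcal E:=\big([Y]^q-[Y_0]^q\big)(Y-Y_0)\geqslant0.$$
By \eqref{size}, on $A_K$ we have
$$\mathcal E-(X-X_0)(Y-Y_0)=\big([Y]^q-X\big)(Y-Y_0)\leqslant\gamma K^{q+1-r}f+\gamma Mf^{q/r}.$$
Therefore \eqref{cancel} implies, for all $K\geqslant K_0$,
\begin{equation}\label{energy}
\iint_{\{\ell\leqslant\ell_0K\}}\mathcal E\leqslant C\iint_{\{\ell>\ell_0K\}}\ell^{\bar q}+CK^{q+1-r}\delta+C\delta^{q/r}.
\end{equation}

\subsection{Proof of Proposition \ref{mp} Concluded}

Let $I:=\iint_Q\ell^{\bar q}$, which is finite. We have $|Y|^{q+1}\leqslant C(1+\mathcal E)$, so \eqref{size} gives $\ell^{q+1}\leqslant C(1+\mathcal E+\ell^{q+1-r}f)$. Hence, by \eqref{energy},
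$$\iint_{\{\ell\leqslant L\}}\ell^{q+1}\leqslant C(1+I)L^{q+1-r}\qquad\text{for }L\geqslant M+1.$$
It follows that the integral of $\ell^{\bar q}$ over $\{L/2<\ell\leqslant L\}$ is at most $C(1+I)L^{\bar q-r}$. Since $r>\bar q$, we can sum over dyadic levels and obtain
\begin{equation}\label{tail}
\iint_{\{\ell>L\}}\ell^{\bar q}\leqslant C(1+I)L^{\bar q-r}\qquad\text{for }L\geqslant M+1.
\end{equation}
Thus $I\leqslant|Q|L^{\bar q}+C(1+I)L^{\bar q-r}$. Choosing $L$ large gives $I\leqslant C$.

By \eqref{tail} the functions $\ell$, and hence the functions $Y$, are equi-integrable. By \eqref{energy} and \eqref{tail},
$$\limsup_{\delta\to0}\iint_Q\min(\mathcal E,1)\leqslant CK^{\bar q-r}\qquad\text{for every }K\geqslant K_0.$$
So $\mathcal E\to0$ in measure. Since $Y_0$ is bounded, $Y\to Y_0$ in measure. Vitali's theorem gives \eqref{goal}, and Proposition \ref{mp} is proved.

\section{Proof of Proposition \ref{pr1}}

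\subsection{Potentials and a Barrier}

Let $u_\epsilon$ and $v_\epsilon$ be the standard space-time mollifications of $u$ and $[u]^q$. They satisfy $\partial_tv_\epsilon=\Delta u_\epsilon$, and they converge to $u$ and $[u]^q$ in $L^1_{loc}$. By Fubini's theorem we can choose a cylinder $Q=B\times(t_1,t_2)\Subset\Omega_T$ around the given point, and a sequence $\epsilon\to0$, such that
\begin{equation}\label{traces}
u_\epsilon\to u\ \text{ in }L^1(\Sigma),\qquad v_\epsilon(\cdot,t_1)\to[u(\cdot,t_1)]^q\ \text{ in }L^1(B).
\end{equation}
Almost every small radius and almost every nearby $t_1$ will do, so one cylinder serves two solutions. Define
$$w_\epsilon(\cdot,t):=\Delta^{-1}v_\epsilon(\cdot,t_1)+\int_{t_1}^tu_\epsilon\,ds,\qquad w(\cdot,t):=\Delta^{-1}[u(\cdot,t_1)]^q+\int_{t_1}^tu\,ds.$$
Then $w_\epsilon\in C^\infty(\overline Q)$, $\cL w_\epsilon=(v_\epsilon,u_\epsilon)$, and $w_\epsilon\to w$ in $L^1(Q)$.

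Fix $g\in C^\infty(\overline Q)$, let $u^g$ be the solution of Lemma \ref{classical}, and put
$$\psi(\cdot,t):=\Delta^{-1}[g(\cdot,t_1)]^q+\int_{t_1}^tu^g\,ds.$$
Then $\cL\psi=([u^g]^q,u^g)$ is bounded, and $\psi=\int_{t_1}^tg\,ds$ on $\Sigma$. By the elliptic $L^s$ estimates, $\psi\in\cV$. We claim that
\begin{equation}\label{claim}
\|w-\psi\|_{L^1(Q)}\leqslant C(Q)\,d(u,g).
\end{equation}

To compensate for the difference of the boundary values, let $\omega_\epsilon(\cdot,t)$ be the harmonic function in $B$ with the boundary values $\big((u_\epsilon-g)^2+\epsilon^2\big)^{1/2}$, and set
$$\Theta_\epsilon(\cdot,t):=-\Delta^{-1}\big|v_\epsilon(\cdot,t_1)-[g(\cdot,t_1)]^q\big|+\int_{t_1}^t\omega_\epsilon\,ds.$$
Then $\Theta_\epsilon\in\cV$, the pair $\cL\Theta_\epsilon$ is bounded, and
\begin{equation}\label{barrier}
\Delta\Theta_\epsilon\leqslant0\leqslant\partial_t\Theta_\epsilon\ \text{ in }Q,\qquad|w_\epsilon-\psi|\leqslant\Theta_\epsilon\ \text{ on }\partial_pQ.
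\end{equation}
By the mean value property, the boundedness of $\Delta^{-1}$ on $L^1(B)$, and \eqref{traces},
$$\limsup_{\epsilon\to0}\|\Theta_\epsilon\|_{L^1(Q)}\leqslant C(Q)\,d(u,g).$$
So \eqref{claim} will follow once we show that, for both signs,
\begin{equation}\label{both}
\big(\pm(w_\epsilon-\psi)-\Theta_\epsilon\big)_+\to0\qquad\text{in }L^1(Q).
\end{equation}

\subsection{Proof of \eqref{both} Under Condition \eqref{condA}}

The function $\rho$ is odd, decreasing in $X$ and increasing in $Y$. Hence, by \eqref{barrier},
$$\rho\big(\cL(\pm w_\epsilon-\Theta_\epsilon)\big)\leqslant\big|[u_\epsilon]^r-[v_\epsilon]^{r/q}\big|.$$
The right-hand side tends to zero in $L^1(Q)$, because $u_\epsilon\to u$ in $L^r(Q)$ and $v_\epsilon\to[u]^q$ in $L^{r/q}(Q)$. Proposition \ref{mp}, applied to $\pm\psi$ and $\pm w_\epsilon-\Theta_\epsilon$, gives \eqref{both}.

\subsection{Proof of \eqref{both} Under Condition \eqref{condB}}

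Apply \eqref{abp} to the functions $\Theta_\epsilon\mp(w_\epsilon-\psi)\in\cV$. By \eqref{barrier}, the integrands on its right-hand side are at most
$$\big([u^g]^q-v_\epsilon\big)_+\,(u_\epsilon-u^g)_+\qquad\text{and}\qquad\big(v_\epsilon-[u^g]^q\big)_+\,(u^g-u_\epsilon)_+,$$
respectively. In each product one factor is uniformly bounded, by \eqref{condB}, and both factors converge in $L^1(Q)$. So the products converge in $L^1(Q)$. Their limits vanish, since $y\mapsto[y]^q$ is increasing. This gives \eqref{both}.

\subsection{Proof of Proposition \ref{pr1} Concluded}

Choose $g_j\in C^\infty(\overline Q)$ with $d(u,g_j)\to0$, and put $u_j=u^{g_j}$. If $u$ is locally bounded, the $g_j$, and hence the $u_j$, can be taken uniformly bounded. By \eqref{claim} the potentials $\psi_j$ converge to $w$ in $L^1(Q)$, so $u_j=\partial_t\psi_j\to w_t=u$ in the sense of distributions. By \eqref{contr}, $u_j$ and $[u_j]^q$ are Cauchy sequences in $L^1_{loc}(Q)$. This proves \eqref{approx}.

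\section{H\"older Continuity and Uniqueness, Proof of Theorems \ref{th1} and \ref{th3}}

\subsection{Sufficiency of \eqref{range}}

Assume \eqref{range} and let $u\in L^r_{loc}(\Omega_T)$ be a distributional solution. Since $r\geqslant r_*>\bar q$, Proposition \ref{pr1} and Lemma \ref{degiorgi} show that $u$ is locally bounded. We apply Proposition \ref{pr1} again, now with uniformly bounded $u_j$. By Lemma \ref{classical}(iv) they are locally equi-H\"older continuous. By Lemma \ref{classical}(iii) with $\beta(y)=y$, their gradients are bounded in $L^2_{loc}(Q)$. Both properties pass to $u$.

\begin{remark}
The same argument with $r=\bar q$ applies under \eqref{condB}. It shows that, if $q(N-2)<N$, every distributional solution that is locally bounded from below is locally H\"older continuous. For $q<1$ this gives another proof of the theorem in \cite{DK}.
\end{remark}

\subsection{Necessity of \eqref{range}}

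If $r<r_*$, Theorem \ref{th2} provides unbounded solutions in $L^r$. If $2r<N(q-1)$, then $q>1$ and $N>2q/(q-1)$. Assuming $0\in\Omega$, the well-known function
$$u(x,t)=\Big(\frac{c\,(T-t)}{|x|^2}\Big)^{\frac1{q-1}},\qquad c=\frac2q\Big(N-\frac{2q}{q-1}\Big),$$
is then an unbounded distributional solution in $L^r_{loc}(\Omega_T)$. This completes the proof of Theorem \ref{th1}.

\subsection{Proof of Theorem \ref{th3}}

Inequality \eqref{kato} is local and is stable under the convergence \eqref{approx}. So it follows from Proposition \ref{pr1} and Lemma \ref{classical}(i).

Put $V=\big|[u_1]^q-[u_2]^q\big|$ and $W=|u_1-u_2|$, so that $V_t\leqslant\Delta W$. Let $\zeta$ be a standard cutoff function for $B_R\subset B_{2R}$, and let $k\geqslant2$ be an integer. For a.e. $t$,
\begin{equation}\label{hp}
y(t):=\int_{\R^N}V(x,t)\,\zeta^k\,dx\leqslant\frac C{R^2}\int_0^t\!\int_{B_{2R}}W\zeta^{k-2},
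\end{equation}
with $C$ independent of $R$. If $q<1$, then $W\in L^1(\Omega_T)$, and $R\to\infty$ gives $V=0$.

If $q>1$ we follow Herrero and Pierre \cite{HP}. Take $k\geqslant2q/(q-1)$. Since $W\leqslant2V^{1/q}$, H\"older's inequality bounds the right-hand side of \eqref{hp} by $CR^{N(1-1/q)-2}\int_0^ty^{1/q}\,ds$. Hence $y(t)\leqslant CR^N(t/R^2)^{q/(q-1)}$. It follows that the averages of $\int_0^tW\,ds$ over $B_R$ tend to zero as $R\to\infty$. This function is non-negative, and it is subharmonic because $\Delta\int_0^tW\,ds\geqslant V(\cdot,t)$. So it vanishes, and $u_1=u_2$.

\section{Appendix A. Proof of Theorem \ref{th4}}

Both sides of \eqref{key} and \eqref{abp} are continuous under convergence of $z$, respectively $z_0$, in $\cW$. By density we may therefore assume that $z\in\cV$, with $z=0$ on $\partial_pQ$ in case (i) and $z\geqslant0$ on $\partial_pQ$ in case (ii). In case (ii) we put $a=b=0$.

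\subsection{A Pointwise Inequality}

Let $h$ be given by Lemma \ref{obstacle} with $c=a+b$. The sum of the two functions $a+\Delta h$ and $b-h_t$ is non-negative, and it vanishes a.e. on $\{h<z\}$. On that set their product is therefore non-positive. On $\{h=z\}$ we have $\cL h=\cL z$ a.e., and the two functions cannot both be negative. Thus
\begin{equation}\label{pointwise}
(a+\Delta h)(b-h_t)\leqslant(a+\Delta z)_+\,(b-z_t)_+\qquad\text{a.e. in }Q.
\end{equation}

In case (ii), \eqref{pointwise} and \eqref{null} give
$$\frac12\sup_t\int_B|Dh|^2\,dx\leqslant\iint_Q(\Delta z)_+(z_t)_-.$$
Since $z_-\leqslant h_-$, inequality \eqref{abp} follows from the Poincar\'e inequality.

\subsection{Proof of Theorem \ref{th4} Concluded}

In case (i) the function $\xi=z-h$ is non-negative and vanishes on $\partial_pQ$. We have
$$(a+\Delta h)(b-h_t)=\big(ab+b\,\Delta z-a\,z_t\big)-h_t\,\Delta h+\big(a\,\xi_t-b\,\Delta\xi\big).$$
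In view of \eqref{pointwise} and \eqref{null}, it remains to show that
\begin{equation}\label{last}
\iint_Q\big(a\,\xi_t-b\,\Delta\xi\big)\geqslant0.
\end{equation}
Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,\epsilon]$ and $\chi'=1$ on $[2\epsilon,\infty)$. Let $\eta(t)\in[0,1]$ be smooth, non-increasing and zero near $t_2$. Since $\xi$ is continuous on $\overline Q$, the function $\eta\chi(\xi)\in\cV$ has compact support in $Q$. Using it as a test function in $a_t+\Delta b=0$, we get
$$\iint_Q\eta\,\chi'(\xi)\big(a\,\xi_t-b\,\Delta\xi\big)=\iint_Q\Big(-a\,\eta'\chi(\xi)+b\,\eta\,\chi''(\xi)|D\xi|^2\Big)\geqslant0.$$
Let $\epsilon\to0$ and $\eta\to1$, and recall that $\cL\xi=0$ a.e. on $\{\xi=0\}$. This proves \eqref{last} and the theorem.

\section{Appendix B. Proof of Theorem \ref{th2}}

In this section $\bar q\leqslant r<r_*$, the function $\rho$ is defined with this $r$, and
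$$\nu(X,Y):=|X|^{r/q}+|Y|^r.$$

\subsection{Periodic Oscillations}

Let $\cP$ be the set of smooth functions $\phi(y,t)$ on $\R^2$ that are $1$-periodic in both variables. For them $\cL\phi=(\phi_{yy},\phi_t)$; later $y$ will be the coordinate $x_1$. For $n\in\mathbb N$ put $\phi^{(n)}(y,t)=n^{-2}\phi(ny,n^2t)$. If $\chi$ is smooth with bounded derivatives, then
\begin{equation}\label{osc}
\cL\big(\chi\,\phi^{(n)}\big)=\chi\cdot(\cL\phi)(ny,n^2t)+O(1/n)\qquad\text{uniformly.}
\end{equation}
For a continuous function $e:\R^2\to[0,\infty)$ define
$$\hat e(Z):=\inf_{\phi\in\cP}\ \sup_{t\in\R}\int_0^1e\big(Z+\cL\phi(y,t)\big)\,dy.$$
Clearly $0\leqslant\hat e\leqslant e$. We take the supremum in $t$, rather than the average, in order to obtain solutions that are continuous in time with values in $L^r$.

\begin{lemma}\label{sepconv}
The function $\hat e$ is convex in each of the variables $X$, $Y$ separately.
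\end{lemma}

\begin{proof}
Let $\mathbf e$ be $(1,0)$ or $(0,1)$, and let $Z_i=Z+s_i\mathbf e$ for $i=1,2$. Assume that $\lambda_1s_1+\lambda_2s_2=0$, where $\lambda_i>0$ and $\lambda_1+\lambda_2=1$. Fix $\phi_1,\phi_2\in\cP$ and put $m_i=\sup_t\int_0^1e(Z_i+\cL\phi_i)\,dy$. We have to show that $\hat e(Z)\leqslant\lambda_1m_1+\lambda_2m_2$.

Let $\delta>0$ be small. Mollifying a periodic step function of mean zero and integrating twice, we find a smooth $1$-periodic function $h$ with $|h''|\leqslant\max|s_i|$ and $h''=s_i$ on disjoint closed arcs $I_i\subset\R/\mathbb Z$ of length $\lambda_i-\delta$. If $\mathbf e=(1,0)$, put $\vartheta=y$ and $\phi_0=h(\vartheta)$. If $\mathbf e=(0,1)$, put $\vartheta=y+kt$ and $\phi_0=h'(\vartheta)/k$, with an integer $k\geqslant1$ so large that $|h'''|\leqslant k\delta$. In both cases $|\cL\phi_0-h''(\vartheta)\mathbf e|\leqslant\delta$.

Take smooth periodic functions $0\leqslant\chi_i\leqslant1$ with disjoint supports and $\chi_i=1$ near $I_i$, and set
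$$\phi=\phi_0+\chi_1(\vartheta)\,\phi_1^{(n)}+\chi_2(\vartheta)\,\phi_2^{(n)}\in\cP.$$
By \eqref{osc}, for large $n$ the function $\cL\phi$ is bounded independently of $\delta$. Where $\vartheta\in I_i$, the point $Z+\cL\phi$ is within $\delta$ of $Z_i+(\cL\phi_i)(ny,n^2t)$. For fixed $t$, the set $\{y:\vartheta\in I_i\}$ is an arc that is covered by at most $n\lambda_i+1$ intervals of length $1/n$. The remaining $y$ have measure $2\delta$. Hence
$$\sup_t\int_0^1e(Z+\cL\phi)\,dy\leqslant\lambda_1m_1+\lambda_2m_2+o(1)$$
as first $n\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{The Staircase}

\begin{lemma}\label{stair}
Let $W\in\R^2$, $L>0$ and $e(Z)=\nu(Z-W)+L|\rho(Z)|$. Then $\hat e(W)\leqslant\gamma|\rho(W)|$, with $\gamma$ independent of $W$ and $L$.
\end{lemma}

\begin{proof}
We prove the bound for every separately convex function $f$ with $0\leqslant f\leqslant e$. This statement is trivial for $W=0$, and it is invariant under $Z\mapsto-Z$ and under the dilations. So we may assume that $W\in S$ and $\ell(W)=1$. Write $W$ as in \eqref{sigma}. Since $\rho(P_\pm)=0$ and $r\geqslant\bar q$,
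$$f(W)\leqslant\sigma f(P)+\nu(P_\pm-W)\leqslant\gamma\,\rho(W)\big(f(P)+1\big).$$
It remains to bound $f(P)$.

Let $P(\lambda)=(-\lambda^q,\kappa\lambda)$ for $\lambda\geqslant1$. Let $\Lambda>1$ and $P'=(-\Lambda^q\lambda^q,\kappa\lambda)$. The point $P(\lambda)$ lies on the horizontal segment from $P'$ to $(\kappa^q\lambda^q,\kappa\lambda)$. The point $P'$ lies on the vertical segment from $P(\Lambda\lambda)$ to $(-\Lambda^q\lambda^q,-\Lambda\lambda)$. At the second endpoint of each segment $\rho$ vanishes, so $f\leqslant\gamma(\Lambda\lambda)^r$ there. Using convexity twice, we get
\begin{equation}\label{step}
f\big(P(\lambda)\big)\leqslant\pi(\Lambda)\,f\big(P(\Lambda\lambda)\big)+\gamma(\Lambda\lambda)^r,\qquad\pi(\Lambda):=\frac{1+\kappa^q}{\Lambda^q+\kappa^q}\cdot\frac{\kappa+\Lambda}{(\kappa+1)\Lambda}.
\end{equation}
Now $\pi(1)=1$ and
$$\pi'(1)=-\frac q{1+\kappa^q}-\frac\kappa{1+\kappa}=-r_*<-r.$$
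So we can fix $\Lambda>1$, depending only on $q$ and $r$, with $\tau:=\pi(\Lambda)\Lambda^r<1$. We iterate \eqref{step} and use $f(P(\lambda))\leqslant\gamma(1+L)\lambda^r$ in the last step. This gives
$$f(P)\leqslant\gamma(1+L)\tau^n+\frac{\gamma\Lambda^r}{1-\tau}\qquad\text{for all }n.$$
Letting $n\to\infty$ completes the proof.
\end{proof}

\subsection{Reduction of the Error}

For a function $F$ on $\cB$ let $\langle F\rangle:=\sup_t\int_{\{x:(x,t)\in\cB\}}|F|\,dx$.

\begin{lemma}\label{onestep}
Let $Z\in C(\overline\cB;\R^2)$ and $\epsilon\in(0,1)$. There is $\varphi\in C_c^\infty(\cB)$ such that
$$\sup|\varphi|\leqslant\epsilon,\qquad\big\langle\rho(Z+\cL\varphi)\big\rangle\leqslant\epsilon,\qquad\big\langle\nu(\cL\varphi)\big\rangle\leqslant\gamma\big\langle\rho(Z)\big\rangle+\epsilon.$$
\end{lemma}

\begin{proof}
Let $\gamma$ be the constant of Lemma \ref{stair}. Put $L=(\gamma\langle\rho(Z)\rangle+1)/\epsilon$ and $e(W,V)=\nu(V)+L|\rho(W+V)|$. It suffices to find $\varphi$ with $\sup|\varphi|\leqslant\epsilon$ and
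\begin{equation}\label{enough}
\big\langle e(Z,\cL\varphi)\big\rangle\leqslant\gamma\big\langle\rho(Z)\big\rangle+\epsilon.
\end{equation}
Let $\delta>0$. By Lemma \ref{stair}, for each $W$ there is $\phi\in\cP$ with
\begin{equation}\label{family}
\sup_t\int_0^1e\big(W,\cL\phi(y,t)\big)\,dy<\gamma|\rho(W)|+\delta.
\end{equation}
The same $\phi$ works in a neighbourhood of $W$. Hence a finite family $\mathcal F\subset\cP$ suffices for all $W$ in the compact set $Z(\overline\cB)$.

Tile $\R^{N+1}$ by cubes of side $d$ in the sheared coordinates $(x,t+x_1)$. Let $C_i$ be the open tiles contained in $\cB$, and let $C_i'$ be the concentric tiles of side $d-d^2$. Because of the shear, no face is contained in a hyperplane $t=\mathrm{const}$. So the measure of the time slices of $\cB\setminus\bigcup C_i'$ tends to zero with $d$, uniformly in $t$.

Let $W_i$ be the value of $Z$ at the centre of $C_i$, and let $\phi_i\in\mathcal F$ satisfy \eqref{family} for $W_i$. Take $\chi_i\in C_c^\infty(C_i)$ with $0\leqslant\chi_i\leqslant1$ and $\chi_i=1$ on $C_i'$, and put
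$$\varphi(x,t)=\sum_i\chi_i(x,t)\,\phi_i^{(n)}(x_1,t).$$
For large $n$ we have $\sup|\varphi|\leqslant\epsilon$, and by \eqref{osc} $\cL\varphi$ is bounded by a constant that depends only on $\mathcal F$. Each time slice $C_{i,t}'$ of $C_i'$ is a rectangular box. By periodicity,
$$\int_{C_{i,t}'}e(W_i,\cL\varphi)\,dx\leqslant|C_{i,t}'|\,\big(\gamma|\rho(W_i)|+\delta\big)+O(1/n)\qquad\text{uniformly in }t.$$
We sum over $i$ and use the uniform continuity of $Z$, and of $e$ and $\rho$ on bounded sets. Choosing first $\delta$, then $d$, and then $1/n$ small enough, we obtain \eqref{enough}.
\end{proof}

\subsection{Proof of Theorem \ref{th2} Concluded}

Let $\mathcal X$ be the completion of $C_c^\infty(\cB)$ in the norm
$$\|\varphi\|:=\sup|\varphi|+\sup_t\|\Delta\varphi(\cdot,t)\|_{L^{r/q}(\R^N)}+\sup_t\|\varphi_t(\cdot,t)\|_{L^r(\R^N)}.$$
Put $\bar Z=([\bar u]^q,\bar u)$. The functional $R(\varphi):=\langle\rho(\bar Z+\cL\varphi)\rangle$ is continuous on $\mathcal X$, so $\mathcal Y:=\{R=0\}$ is a complete metric space. For $\varphi\in\mathcal Y$ the function
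$$u:=\bar u+\varphi_t$$
satisfies $[u]^q=[\bar u]^q+\Delta\varphi$. It is therefore a distributional solution of \eqref{eq}. It equals $\bar u$ outside $\cB$, and $u-\bar u\in C([0,T];L^r(\Omega))$.

Starting from any $\varphi\in C_c^\infty(\cB)$, apply Lemma \ref{onestep} repeatedly, with a rapidly decreasing sequence of numbers $\epsilon$, and add up the corrections. The series converges in $\mathcal X$. Thus for every $\epsilon>0$ there is $\tilde\varphi\in\mathcal Y$ with
\begin{equation}\label{correct}
\sup|\tilde\varphi-\varphi|\leqslant\epsilon,\qquad\|\tilde\varphi-\varphi\|\leqslant\gamma\big(R(\varphi)^{1/r}+R(\varphi)^{q/r}\big)+\epsilon.
\end{equation}
In particular $\mathcal Y$ is infinite.

For a ball $O\subset\cB$ and $k\in\mathbb N$ consider the closed sets
$$\mathcal Y^\pm_{O,k}:=\{\varphi\in\mathcal Y:\ \pm\varphi_t\leqslant k\ \text{ a.e. in }O\}.$$
We claim that they have empty interior in $\mathcal Y$. Let $\varphi_0\in\mathcal Y$. Arbitrarily close to $\varphi_0$ in $\mathcal X$ there is $\varphi\in C_c^\infty(\cB)$ with $\pm\varphi_t>k$ at the centre $(x_0,t_0)$ of $O$. Indeed, to a smooth approximation of $\varphi_0$ we can add
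$$\delta^2\,\omega\Big(\frac{x-x_0}{\delta},\frac{t-t_0}{\delta^2}\Big),$$
where $\omega\in C_c^\infty(\R^{N+1})$ is fixed with $\pm\omega_t(0,0)$ large. The norm of this term tends to zero with $\delta$. Since $R(\varphi)$ is small, the function $\tilde\varphi$ of \eqref{correct} is close to $\varphi_0$ as well. As $\epsilon\to0$ we have $\tilde\varphi_t\to\varphi_t$ in the sense of distributions, so $\tilde\varphi\notin\mathcal Y^\pm_{O,k}$ for small $\epsilon$. This proves the claim.

Let $O$ run through a countable base of $\cB$. By Baire's theorem, the elements of $\mathcal Y$ that lie in none of the sets $\mathcal Y^\pm_{O,k}$ are dense in $\mathcal Y$, so there are infinitely many of them. The corresponding solutions $u$ are distinct, and they are essentially unbounded from above and from below on every non-empty open subset of $\cB$. Theorem \ref{th2} is proved.

\end{document}
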